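\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
\newtheorem*{theo}{Theorem A}
\newtheorem*{coro}{Corollary B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Mc}{M^{\mathrm{can}}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sL}{\mathcal{L}}

\begin{document}

\title[Twisted products and a global Murphy's law]{Deformations of twisted products and a global Murphy's law for varieties of general type}
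\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which schemes occur as connected components of the moduli space of varieties of general type: they are exactly the connected quasi-projective schemes defined over a number field. For the moduli space of stable varieties the answer is the same, with ``projective'' in place of ``quasi-projective''.

Mathematics Subject Classification (2020): 14J10, 14D15, 14D22.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{canonical model} is a normal projective variety with canonical singularities and ample canonical class. By \cite{BCHM}, canonical models correspond bijectively to birational classes of varieties of general type. Their coarse moduli scheme $\Mc$ is open in the moduli scheme $\Mb$ of stable varieties in the sense of Koll\'ar, Shepherd-Barron and Alexeev; we let the dimension and the volume take all values. These schemes are defined over $\mathbb{Q}$, and the connected components of $\Mb$ are projective \cite{Kol23}.

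Vakil \cite{Vak} proved that every singularity of finite type over $\mathbb{Z}$ appears, up to a smooth factor, on the moduli space of surfaces of general type, and asked whether the smooth factor can be removed. Manetti \cite{Man} used deformations of products to obtain commuting varieties, again up to a smooth factor, from irregular surfaces. The germ $\Spec\CC[x]/(x^2)$ is realized exactly, by a surface with ample canonical bundle, in \cite{BBP}.

These results concern germs, or isolated points of the moduli space. Whole components have been described in special cases, for instance for products \cite{BHPS} and for certain stable surfaces of small volume \cite{ALS}. The closest global statement that we know is due to Koll\'ar \cite{Kol06}, who realized every smooth toric variety as a moduli space of polarized rational varieties; in his versal examples the prescribed space is a closed subscheme of a larger moduli space.

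Here we show that quasi-projectivity and the field of definition are the only restrictions on a component of $\Mc$.

\begin{theo}
Let $Z$ be a complex quasi-projective scheme defined over $\Qb$, and let $c\ge 3$. There is a flat projective family $\sX\to Z$ such that:
\begin{enumerate}
\item every fibre is a Gorenstein canonical model, smooth in codimension $c$;
\item at every point of $Z$ the family is the universal deformation of its fibre;
\item the moduli map is an isomorphism of schemes from $Z$ onto a union of connected components of $\Mc$.
\end{enumerate}
If $Z$ is projective, its image is also a union of connected components of $\Mb$.
\end{theo}

\begin{coro}
A connected complex scheme is isomorphic to a connected component of $\Mc$ (respectively, of $\Mb$) if and only if it is quasi-projective (respectively, projective) and defined over $\Qb$.
\end{coro}

\textbf{Example.} Every projective space and every abelian variety over $\Qb$ is a component of $\Mb$. So is the union of coordinate subspaces attached to a finite connected simplicial complex; hence every finitely presented group is the fundamental group of a component. By (2), every germ of a scheme of finite type over $\Qb$ is the deformation space of a canonical model, with no smooth factor.

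\medskip

Singular fibres cannot be avoided in Theorem A, since a smooth family of canonically polarized manifolds over $\PP^1$ is isotrivial \cite{VZ}. Our varieties have large dimension, depending on $Z$. We do not know whether the dimension can be bounded, or whether the general fibre can be taken smooth.

The proof has three parts. In Sections 2 and 3 we construct a family of smooth blow-ups $Y_z$ of a projective space which is universal at every $z\in Z$. As in \cite{Mnev,Vak}, the starting point is an incidence configuration. To reach the whole of $Z$ we write its closure as a linear section of a Veronese variety, as is done for quiver Grassmannians in \cite{Rei}.

The second part, Sections 4 and 5, is the main one: we make the canonical class ample. Vakil does this by a cover branched along general ample divisors. Such divisors bring moduli of their own, and they degenerate. We use instead bundles of hyperplane arrangements over $Y_z$, obtained by projecting a fixed set of points from a moving point, as in Kapranov's construction \cite{Kap}. These bundles are rigid and remain log terminal for every $z$. We take a Kummer cover branched along the hyperplanes \cite{Hir,Par}, and we remove its non-equivariant deformations by a twisted product with a rigid surface. This last step rests on the K\"unneth description of deformations of products used in \cite{Man}.

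In Section 6 we determine the isomorphisms and the limits of the resulting varieties.

\section{Notation and basic facts}

We work over $\CC$. Varieties are irreducible, points are closed, and $\PP(V)$ is the space of lines in $V$. The letter $A$ denotes a local artinian $\CC$-algebra and $\Def_X$ the functor of flat deformations of $X$. A deformation is \emph{universal} if its completed base prorepresents $\Def_X$. We use the following standard facts.

\begin{itemize}
\item A canonical model $X$ has finite automorphism group and no vector fields. If $X$ is Gorenstein, all its flat deformations are stable families. The completed local ring of $\Mb$ at $X$ is then $R^{\Aut(X)}$, where $R$ prorepresents $\Def_X$; see \cite{Kol23}.

\item If $C$ is a smooth subscheme of codimension $\ge2$ in a smooth projective variety $W$, then blowing up identifies the deformations of the pair $(W,C)$ with those of $\Bl_CW$; see \cite{Hor}.

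\item Let $X$ be Cohen--Macaulay and let $X^\circ\subset X$ be open, with complement of codimension $\ge4$. Then $H^i(X,E)=H^i(X^\circ,E)$ for $E$ locally free and $i\le2$, and $\Def_X\to\Def_{X^\circ}$ is injective.
\end{itemize}

\begin{lemma}\label{lem.compare}
Let $f\colon X\to Y$ be a surjective morphism from a Gorenstein canonical model to a smooth projective variety. Let $X^\circ\subset X$ be a smooth open subset with complement of codimension $\ge4$. Assume that:
\begin{enumerate}
\item $f$ extends to a morphism $X_R\to Y_R$ of formal deformations over a complete local ring $R$, with $Y_R$ universal;
\item $\dim H^1(X^\circ,T_X)\le\dim H^1(Y,T_Y)$.
\end{enumerate}
Then $X_R$ is universal. Moreover, $df$ maps the tangent space of $\Def_X$ isomorphically onto the subspace $H^1(Y,T_Y)$ of $H^1(X^\circ,f^*T_Y)$.
\end{lemma}

\begin{proof}
The map $\Oh_Y\to Rf_*\Oh_X$ splits, by the trace of a resolution of a multisection. Hence
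\[ f^*\colon H^i(Y,T_Y)\to H^i(X^\circ,f^*T_Y)\]
is injective for $i\le2$. The Kodaira--Spencer maps of $X_R^\circ$ and $Y_R$ satisfy $df\circ\kappa_X=f^*\circ\kappa_Y$. Therefore $\kappa_X$ is injective, and it is bijective by (2).

Let $A'\to A$ be a small extension and let $R\to A$ be a homomorphism. The obstructions to lifting $X_A^\circ$ and $Y_A$ satisfy $df(o_X)=f^*(o_Y)$. Thus, if $X_A^\circ$ lifts, then $Y_A$ lifts, and so does $R\to A$. By the standard smoothness criterion, $R$ is a hull of $\Def_{X^\circ}$. In particular the injection $\Def_X\to\Def_{X^\circ}$ is bijective, and $R$ is a hull of $\Def_X$. This functor is prorepresentable because $X$ has no vector fields.
\end{proof}

\section{Rigid configurations of points and lines}

We need a version of von Staudt's construction that avoids a given linear subspace.

\begin{lemma}\label{lem.staudt}
Let $F\subset\PP^n$ be a linear subspace of codimension $\ge3$ and let $Q\subset\PP^n(\Qb)$ be finite. There are a finite set of points $\sP\supset Q$ and a finite set of lines $\sL$ such that:
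\begin{enumerate}
\item $\sP\cap F\subset Q$, and each line of $\sL$ meets $F$ in at most one point, which belongs to $Q$;
\item every point common to two lines of $\sL$ belongs to $\sP$;
\item every deformation of $(\sP,\sL)$ in $\PP^n_A$ that preserves the incidences is made constant by a unique automorphism of $\PP^n_A$ reducing to the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose general affine coordinates over $\Qb$, with origin $e_0$. Let $e_i$ be the point at infinity and $u_i$ the unit point of the $i$-th axis. The points of $Q$ are affine and their coordinates are nonzero.

For each coordinate $\alpha$ of a point of $Q$, choose a separable integer polynomial vanishing at $\alpha$. Write it as $f_+-f_-$, where $f_\pm$ have nonnegative coefficients. Let $K\subset\Qb$ consist of $0$, $1$, all the $\alpha$, and all intermediate results in the computation of $f_\pm(\alpha)$ from $0,1,\alpha$ by sums and products.

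In each plane $\langle e_0,e_i,e_j\rangle$, with coordinates $x,y$, take the line at infinity and the lines
\[ x=a,\qquad y=a,\qquad x+y=a,\qquad y=ax\qquad(a\in K).\]
For $q\in Q$ and $I\subset\{1,\dots,n\}$, let $q_I$ be obtained from $q$ by replacing with $0$ the coordinates not in $I$. Take also the lines $\langle q_I,e_i\rangle$ for $i\notin I$. This defines $\sL$. Let $\sP$ be the set of all points common to two of these lines. It contains the points $e_i$, $u_i$, $q_I$ and the grid $K\times K$ in each plane.

A general plane misses $F$. The stabilizer of $q$ in the projective group is transitive on the lines through $q$ and on the lines not through $q$. So, for general coordinates, $\langle q_I,e_i\rangle$ is either a general line, which misses $F$, or a general line through $q$, which meets $F$ at most in $q$. This proves (1), and (2) holds by construction.

Consider a deformation over $A$. A unique automorphism reducing to the identity makes all $e_i$ and $u_i$ constant. Fix one of the planes. Its axes and its line at infinity are constant. The lines $x=a$ and $y=a$ join $e_j$, respectively $e_i$, to a point of an axis. Hence they deform to lines $x=\tilde a$ and $y=\hat a$ of the same plane, with $\tilde0=\hat0=0$ and $\tilde1=\hat1=1$.

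It follows that the line $y=x$ is constant, so $\hat a=\tilde a$. The line $x+y=1$ is constant, and so is its point at infinity. The lines $x+y=a$ and $y=ax$ now give
\[ \widetilde{a+b}=\tilde a+\tilde b,\qquad \widetilde{ab}=\tilde a\,\tilde b,\]
whenever $a$, $b$ and their sum, respectively their product, lie in $K$. Therefore $f_+(\tilde\alpha)=f_-(\tilde\alpha)$, and $\tilde\alpha=\alpha$ by separability. Thus $\tilde a=a$ for all $a\in K$, and the configurations in the planes are constant.

If $i\ne j$ belong to $I$, then $q_I$ is the intersection of $\langle q_{I\setminus i},e_i\rangle$ and $\langle q_{I\setminus j},e_j\rangle$. By induction on $|I|$ all the $q_I$ are constant. Hence so are all the lines and their intersections.
\end{proof}

\section{Families of blown-up projective spaces}

Let $Z$ be as in Theorem A. Write $Z=\overline Z\setminus Z'$, where $Z'\subset\overline Z\subsetneq\PP^m$ are closed subschemes defined over $\Qb$ and $m\geq 1$. If $Z$ is projective, take $Z'=\emptyset$. Choose $\delta$ such that both subschemes are cut out by forms of degree $\delta$, and put $U=S^\delta(\CC^{m+1})\oplus\CC^2$.

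Let $W_1\subset\PP(U)$ be the Veronese image of $\PP^m$. Let $W_2$ and $W_0$ be the linear subspaces of $\PP(U)$ defined by the degree $\delta$ equations of $\overline Z$ and of $Z'$, regarded as linear forms vanishing on $\CC^2$. Then, as schemes,
\[ \overline Z=W_1\cap W_2,\qquad Z'=\overline Z\cap W_0 .\]
Each $W_i$ is a smooth variety of positive dimension, cut out by quadrics and not contained in $\overline Z$.

Embed $F=\PP(U\oplus U\oplus U)$ linearly in $\PP^n$ with codimension $3$. The subvarieties
\begin{gather*}
S_0=\{(u,0,0)\mid [u]\in W_0\},\qquad S_1=\{(0,u,0)\mid [u]\in W_1\},\\
S_2=\{(0,0,u)\mid [u]\in W_2\},\qquad S_3=\{(u,u,0)\},\qquad S_4=\{(u,0,u)\}
\end{gather*}
of $F$ are pairwise disjoint. To $z=[u]\in\overline Z$ we attach the points
\begin{gather*}
p_0=(u,0,0),\qquad p_1=(0,u,0),\qquad p_2=(0,0,u),\\
p_3=(u,u,0),\qquad p_4=(u,0,u),
\end{gather*}
the line $\ell_1$ through $p_0,p_1,p_3$, and the line $\ell_2$ through $p_0,p_2,p_4$. We have $p_i\in S_i$ for $i\ge1$, while $p_0\in S_0$ exactly when $z\in Z'$.

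Choose finite sets $Q_i\subset S_i(\Qb)$ containing no point $p_i(z)$ with $z\in\overline Z$, and so large that no nonzero section of the normal bundle of $S_i$ vanishes on $Q_i$. Choose also finitely many points $q_j\in\PP^n(\Qb)\setminus F$, called \emph{markers}. They will be specified in Section 4, in a way that depends only on $F\subset\PP^n$ and $c$. Apply Lemma \ref{lem.staudt} to the union of the $Q_i$ and the markers.

The \emph{centres} for $z$ are the points of $\sP$, the lines of $\sL$, the $S_i$, the $p_i(z)$ and the $\ell_i(z)$. They are labelled by a set independent of $z$. Each centre is smooth, has codimension $\ge3$ and is cut out by quadrics. Two centres of positive dimension meet only in point centres, and there their tangent spaces intersect trivially.

Let $Y_z$ be obtained from $\PP^n$ by blowing up the point centres, and then the strict transforms of the other centres, which are disjoint. The incidences among centres are constant over $Z$ and over $Z'$. So the $Y_z$ form a smooth projective family
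\[ \sY\to\Sigma:=Z\sqcup Z'.\]
The part over $Z'$ will be used to control limits.

For each centre $\Lambda$ we have $I_\Lambda\Oh_{Y_z}=\Oh(-D_\Lambda)$ for a divisor $D_\Lambda$, and $Y_z$ is the blow-up of $\prod_\Lambda I_\Lambda$. If $\Lambda$ is a point, $D_\Lambda$ is a prime divisor. We write $E_j=D_{q_j}$ and denote by $H$ the hyperplane class. The classes $2H-D_\Lambda$ are base point free, and $H+\sum_\Lambda(2H-D_\Lambda)$ is ample.

\begin{proposition}\label{prop.Y}
The family $\sY\to\Sigma$ is universal at every point.
\end{proposition}

\begin{proof}
A deformation of $Y_z$ over $A$ is given by deformations $q_A\subset\PP^n_A$ of the point centres, together with deformations $\widetilde\Lambda_A$ of the strict transforms inside the blow-up of the $q_A$.

The morphism $b\colon\widetilde\Lambda\to\Lambda$ satisfies $Rb_*\Oh=\Oh$. Hence $\widetilde\Lambda_A\to\PP^n_A$ factors through an embedded deformation $\Lambda_A$ of $\Lambda$. If $q\in\Lambda$, the exceptional divisor over $q_A$ cuts on $\widetilde\Lambda_A$ a nonempty $A$-flat scheme, which maps into both $q_A$ and $\Lambda_A$. Thus $q_A\subset\Lambda_A$. Moreover $\widetilde\Lambda_A$ is the strict transform of $\Lambda_A$, since both are flat and they agree away from the exceptional divisors. So the deformation of $Y_z$ comes from a deformation of the centres that preserves the incidences.

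By Lemma \ref{lem.staudt} we may assume that $\sP$ and $\sL$ are constant. By the choice of $Q_i$ and induction on the length of $A$, the $S_i$ are constant too. Write the deformed points $p_1,\dots,p_4$ as $(0,v,0)$, $(0,0,v')$, $(w,w,0)$, $(w',0,w')$, with $[v]\in W_1(A)$ and $[v']\in W_2(A)$. Since $p_0$ lies on both lines,
\[ p_0=\alpha(0,v,0)+\beta(w,w,0)=\alpha'(0,0,v')+\beta'(w',0,w'),\]
where $\alpha,\beta,\alpha',\beta'$ are units of $A$. Comparing the three components gives $[v]=[w]=[w']=[v']\in\overline Z(A)$ and $p_0=(w,0,0)$. If $z\in Z'$, then also $p_0\in S_0(A)$, so this point lies in $Z'(A)$. Hence every deformation is induced from $\Sigma$.

An isomorphism between two induced deformations descends to an automorphism of $\PP^n_A$ that fixes $\sP$. This automorphism is the identity. So the two sections $p_0$ coincide, and so do the two $A$-points of $\Sigma$.
\end{proof}

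\section{Rigid bundles of hyperplane arrangements}

Put $N_t=\binom{n+t}{n}$. Choose $d\ge c+3$ so large that
\begin{equation}\label{equ.d}
N_d\le 2N_{d-2}-2,\qquad \nu:=2N_d\le(2d-6)^n .
\end{equation}
We take $\nu+2$ markers, subject to the following conditions.
\begin{enumerate}
\item[(M1)] For $t=1,\ d-2,\ d$, any $N_t$ markers impose independent conditions on forms of degree $t$.
\item[(M2)] On the blow-up of $\PP^n$ at any $\nu$ markers, $(2d-5)H-\sum E_j$ is ample.
\item[(M3)] Distinct ordered $(n+3)$-tuples of markers are not projectively equivalent.
\end{enumerate}
General points satisfy (M1) and (M3). Condition (M2) is open, and it holds for $\nu$ points of a reduced complete intersection of $n$ hypersurfaces of degree $2d-6$, because then $(2d-6)H-\sum E_j$ is nef. So general $\Qb$-points satisfy all three conditions.

Every centre $\Lambda$ contains at most two markers. Fix a set $J_\Lambda$ of $\nu$ indices $j$ with $q_j\notin\Lambda$, independent of $z$. In the rest of this section we fix $z\in\Sigma$ and write $Y=Y_z$.

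Put $L_\Lambda=dH-D_\Lambda$ and
\[ V_\Lambda=H^0(Y,L_\Lambda)=H^0(\PP^n,I_\Lambda(d)).\]
The line bundle $L_\Lambda$ is the pull-back of a very ample line bundle on $\Bl_\Lambda\PP^n$. Define vector bundles of rank $k_\Lambda=\dim V_\Lambda-1$ by
\[ 0\to\sE_\Lambda\to V_\Lambda\otimes\Oh_Y\to L_\Lambda\to0,\qquad \sK_\Lambda=\sE_\Lambda^\vee .\]
Note that $n+1<k_\Lambda<N_d$.

For $j\in J_\Lambda$, evaluation at $q_j$ is an element of $V_\Lambda^\vee$. It gives a section of $\sK_\Lambda$ that vanishes on $E_j$, hence a section
\[\sigma_j\in H^0(Y,\sK_\Lambda(-E_j)).\]
Up to a nonzero scalar, the linear form $\sigma_j(y)$ on the fibre $\sE_{\Lambda,y}$ is $s\mapsto s(q_j)$ if $y\notin E_j$. If $y\in E_j$ lies over the tangent direction $v$ at $q_j$, it is $s\mapsto ds_{q_j}(v)$.

\begin{lemma}\label{lem.klt}
For every $y\in Y$:
\begin{enumerate}
\item any $d-2$ of the forms $\sigma_j(y)$, $j\in J_\Lambda$, are linearly independent;
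\item the hyperplanes $\sigma_j(y)=0$, each with coefficient $1/2$, form a klt pair on $\PP(\sE_{\Lambda,y})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar y$ be the image of $y$ in $\PP^n$. Let $f$ be a quadric containing $\Lambda$ and no $q_j$ with $j\in J_\Lambda$.

(1) Let $I\subset J_\Lambda$ have $d-2$ elements and let $j\in I$. For each $i\in I\setminus\{j\}$ choose a linear form vanishing at $q_i$ and not at $q_j$. Choose one more linear form vanishing at $\bar y$; require it to be nonzero at $q_j$ if $\bar y\ne q_j$, and nonzero on the direction $v$ if $\bar y=q_j$. Let $s$ be the product of $f$ and these $d-2$ forms.

Then $s\in\sE_{\Lambda,y}$ and $\sigma_j(y)(s)\ne0$. For $i\in I\setminus\{j\}$ we have $\sigma_i(y)(s)=0$; in the case $\bar y=q_i$ this holds because $s$ vanishes twice at $q_i$.

(2) Let $W\ne0$ be an intersection of some of the hyperplanes, of codimension $\rho\ge1$ in $\sE_{\Lambda,y}$. Let $I$ index all the hyperplanes containing $W$. By \cite[Corollary 0.3]{Mus} we must show that $|I|<2\rho$. If $|I|\le d-2$, then $|I|=\rho$ by (1). So assume $|I|>d-2$; then $\rho\ge d-2\ge2$.

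Every element of $W$ vanishes at all $q_j$ with $j\in I$. Thus $|I|<N_d$ by (M1), and the evaluations at these points span a subspace of $V_\Lambda^\vee$ of dimension at most $\rho+1$. On the other hand $V_\Lambda\supset f\cdot H^0(\Oh(d-2))$, so by (M1) this dimension is at least $\min(|I|,N_{d-2})$. Therefore either $|I|\le\rho+1<2\rho$, or $\rho\ge N_{d-2}-1$. In the second case $2\rho\ge N_d>|I|$ by (\ref{equ.d}).
\end{proof}

\begin{lemma}\label{lem.rigid}
We have $H^1(Y,\mathcal{E}nd\,\sK_\Lambda)=0$, and $H^0(Y,\sK_\Lambda(-E_j))=\CC\sigma_j$ for $j\in J_\Lambda$.
\end{lemma}

\begin{proof}
We omit the index $\Lambda$. We have $H^1(\Oh_Y)=0$, and $H^i(L^{-1})=0$ for $i\le2$ by Kawamata--Viehweg vanishing. The sequence defining $\sE$ gives $H^1(\sE)=0$, because $V=H^0(L)$. Its twist by $L^{-1}$ gives $H^2(\sE\otimes L^{-1})=0$. Tensoring
\[ 0\to L^{-1}\to V^\vee\otimes\Oh_Y\to\sK\to0\]
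with $\sE$, we get $H^1(\sE\otimes\sK)=0$.

The last sequence also gives $H^0(\sK)=V^\vee$. A linear form on $V$ gives a section vanishing on $E_j$ exactly when it is a multiple of the evaluation at $q_j$.
\end{proof}

Consider the $\mathbb{Q}$-divisors
\[\Theta_\Lambda=L_\Lambda-\tfrac12\sum_{j\in J_\Lambda}E_j
=(2H-D_\Lambda)+\tfrac12H+\tfrac12\Big((2d-5)H-\sum_{j\in J_\Lambda}E_j\Big).\]
By (M2), their sum is ample. Fix an even integer $r>c$ such that $K_Y+r\sum_\Lambda\Theta_\Lambda$ is ample for every $z\in\Sigma$.

Let $\pi\colon P\to Y$ be the fibre product of $r$ copies of $\PP(\sE_\Lambda)$ for every centre $\Lambda$. We index the factors by pairs $a=(\Lambda,i)$ with $1\le i\le r$, and write $V_a$, $\sK_a$, $k_a$, $J_a$ for the objects attached to $\Lambda$. Then $P\subset Y\times\prod_a\PP(V_a)$. Let $\xi_a$ be the hyperplane class of $\PP(V_a)$. The section $\sigma_j$ defines a smooth prime divisor
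\[\Delta_{a,j}\in|\xi_a-E_j|,\qquad j\in J_a .\]
Put $\Delta=\sum\Delta_{a,j}$, and let $P^\circ$ be the set of points lying on at most $c$ components of $\Delta$. By Lemma \ref{lem.klt}(1), the complement of $P^\circ$ has codimension $>c$, and on $P^\circ$ the divisor $\Delta$ has normal crossings relative to $Y$.

\begin{proposition}\label{prop.P}
The pair $(P,\frac12\Delta)$ is klt, $K_P+\frac12\Delta$ is ample, and
\[\dim H^1(P^\circ,T_P(-\log\Delta))\le\dim H^1(Y,T_Y).\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem.klt}, every fibre of the smooth morphism $\pi$ is a product of klt pairs. So $(P,\frac12\Delta)$ is klt by inversion of adjunction \cite[Theorem 5.50]{KM}. Since $\det\sK_\Lambda=L_\Lambda$,
\[ K_P+\tfrac12\Delta=\pi^*\Big(K_Y+r\sum_\Lambda\Theta_\Lambda\Big)+\sum_a(N_d-k_a)\xi_a .\]
This is the restriction of an ample class on $Y\times\prod_a\PP(V_a)$.

On $P^\circ$ there are exact sequences
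\begin{gather*}
0\to T_{P/Y}(-\log\Delta)\to T_P(-\log\Delta)\to\pi^*T_Y\to0,\\
0\to T_{P/Y}(-\log\Delta)\to T_{P/Y}\to\bigoplus_{a,j}\Oh_{\Delta_{a,j}}(\Delta_{a,j})\to0 .
\end{gather*}
Removing $P\setminus P^\circ$ does not change $H^1$ of vector bundles on $P$, nor $H^0$ of line bundles on $\Delta_{a,j}$. By Lemma \ref{lem.rigid},
\begin{gather*}
H^1(P,T_{P/Y})=\bigoplus_aH^1(Y,\mathcal{E}nd\,\sK_a/\Oh_Y)=0,\\
H^0(\Oh_{\Delta_{a,j}}(\Delta_{a,j}))=H^0(Y,\sK_a(-E_j)/\Oh_Y\sigma_j)=0 .
\end{gather*}
Hence $H^1(P^\circ,T_{P/Y}(-\log\Delta))=0$. Therefore $H^1(P^\circ,T_P(-\log\Delta))$ injects into $H^1(P^\circ,\pi^*T_Y)=H^1(Y,T_Y)$.
\end{proof}

\section{Deformations of twisted products}

The components of $\Delta$ are indexed by a set $\mathcal I$ which is a disjoint union of $r\times\nu$ arrays, one for each centre; rows correspond to factors $a$ and columns to markers. Identify the subsets of $\mathcal I$ with vectors in $\mathbb F_2^{\mathcal I}$. Let $G$ be the quotient of $\mathbb F_2^{\mathcal I}$ by the span of all rows and columns. Its characters are the subsets $\chi$ meeting every row and every column in an even number of elements. For such $\chi$, the expression
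\[ \mathcal M_\chi=\tfrac12\sum_{(a,j)\in\chi}(\xi_a-E_j)\]
is an integral combination of the $\xi_a$ and the $E_j$, and so defines a line bundle on $P$. Multiplication by the equations of the $\Delta_{a,j}$ with $(a,j)\in\chi\cap\chi'$ gives maps
\[\mathcal M_\chi^{-1}\otimes\mathcal M_{\chi'}^{-1}\to\mathcal M_{\chi+\chi'}^{-1}.\]
They make $\mathcal A=\bigoplus_\chi\mathcal M_\chi^{-1}$ an algebra, and $\widetilde P=\Spec\mathcal A$ is a finite flat $G$-cover of $P$; see \cite{Par}. Let $\widetilde P^\circ$ be the preimage of $P^\circ$.

\begin{lemma}\label{lem.cover}
$\widetilde P$ is a Gorenstein canonical model, $\widetilde P^\circ$ is smooth, and
\[ H^1(\widetilde P^\circ,T_{\widetilde P})^G=H^1(P^\circ,T_P(-\log\Delta)).\]
\end{lemma}

\begin{proof}
In one array, a sum of rows and columns has entries $x_i+y_j$. If $y$ is not constant, every row contains a nonzero entry. If $y$ is constant, the sum is a union of rows. So a nonzero relation in $G$ involves at least $\min(r,\nu)>c$ basis vectors.

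Hence, locally over $P^\circ$, the cover is a disjoint union of copies of the cover obtained by extracting square roots of the equations of the branches of $\Delta$. Thus $\widetilde P^\circ$ is smooth, and the invariant vector fields are the vector fields on $P^\circ$ tangent to $\Delta$. This gives the last formula.

The scheme $\widetilde P$ is Cohen--Macaulay and smooth in codimension one, hence normal. It is connected because $H^0(\mathcal M_\chi^{-1})=0$ for $\chi\ne0$.

Since $r$ and $\nu$ are even, $\chi_0=\mathcal I$ is a character. The sets $\chi$ and $\chi+\chi_0$ are disjoint, so multiplication followed by projection is a perfect pairing $\mathcal A\otimes\mathcal A\to\mathcal M_{\chi_0}^{-1}$. By duality, the dualizing sheaf of $\widetilde P$ is the pull-back of the line bundle $K_P+\mathcal M_{\chi_0}\sim_{\mathbb Q}K_P+\frac12\Delta$. By Proposition \ref{prop.P} and \cite[Proposition 5.20]{KM}, it is ample and $\widetilde P$ is klt. A Gorenstein klt variety is canonical.
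\end{proof}

There is a smooth compact quotient of the complex $2$-ball whose fundamental group surjects onto that of a curve of genus $\ge2$. This follows from Livn\'e's examples; see \cite[\S2.2]{LS}. Its subgroups of finite index surject onto free groups of arbitrarily large rank, so one of them surjects onto $G$. We obtain a smooth compact ball quotient surface $B$ with a free action of $G$. The bundle $K_B$ is ample, and $H^0(T_B)=H^1(T_B)=0$ by \cite{CV}.

Restoring the index $z$, we define the \emph{twisted product}
\[ X_z=(\widetilde P_z\times B)/G ,\]
where $G$ acts diagonally.

The spaces $V_\Lambda$ form vector bundles over $\overline Z$, because the centres that move are linear. The sections $\sigma_j$ and the algebra $\mathcal A$ are defined over $\Sigma$ by the same formulas, compatibly with base change. Hence the $X_z$ are the fibres of a flat projective family $\sX\to\Sigma$, which has a morphism to $\sY$ over $\Sigma$.

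\begin{theorem}\label{thm.universal}
For every $z\in\Sigma$, the variety $X_z$ is a Gorenstein canonical model, smooth in codimension $c$, and the family $\sX\to\Sigma$ is universal at $z$.
\end{theorem}

\begin{proof}
The action on $\widetilde P\times B$ is free, so the first assertion follows from Lemma \ref{lem.cover}.

Let $X^\circ=(\widetilde P^\circ\times B)/G$. Vector fields on $\widetilde P^\circ$ extend to the canonical model $\widetilde P$, so they vanish. Since also $H^0(T_B)=H^1(T_B)=0$, the K\"unneth formula gives
\[ H^1(\widetilde P^\circ\times B,T_{\widetilde P\times B})=H^1(\widetilde P^\circ,T_{\widetilde P}).\]
Taking invariants, we get $H^1(X^\circ,T_{X_z})=H^1(P^\circ,T_P(-\log\Delta))$. By Propositions \ref{prop.Y} and \ref{prop.P}, Lemma \ref{lem.compare} applies to $X_z\to Y_z$.
\end{proof}

\section{The components of the moduli space}

\begin{proposition}\label{prop.iso}
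Let $z,z'\in\Sigma$ and let $\phi\colon X_z\to X_{z'}$ be an isomorphism. Then $z=z'$, and $\phi$ preserves $X^\circ$ and commutes with the projection to $Y_z$.
\end{proposition}

\begin{proof}
We first show that every morphism $\widetilde P_z\to B/G$ is constant. For $y\in Y_z$, the forms $\sigma_j(y)$ embed $\sE_{\Lambda,y}$ in $\CC^{J_\Lambda}$, by (M1). The preimage of $\PP(\sE_{\Lambda,y})$ under the map that squares the coordinates is a complete intersection of quadrics of dimension $\ge2$. It is connected and simply connected by the Lefschetz theorem for complete intersections \cite{GM}. The fibre of $\widetilde P_z$ over $y$ is the image of a product of such complete intersections. A morphism from this product to $B/G$ lifts to the ball, so it is constant. Thus our morphism factors through $Y_z$. As $Y_z$ is simply connected, it is constant.

Consequently $\phi$ is compatible with the projections to $B/G$, up to an automorphism of $B/G$. These projections are analytic fibre bundles. Their fibres $\widetilde P_z$ and $\widetilde P_{z'}$ have finite automorphism groups, and their monodromy groups are $G$. So on each fibre $\phi$ is an isomorphism $\widetilde P_z\to\widetilde P_{z'}$ conjugating $G$ to $G$. It induces an isomorphism $P_z\to P_{z'}$ that respects the branch divisors; in particular $\phi$ respects $X^\circ$.

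The fibres of $\pi$ are products of projective spaces of dimension $>n$, which have only constant maps to $n$-folds. Hence this isomorphism descends to an isomorphism $\psi\colon Y_z\to Y_{z'}$.

Two components of $\Delta$ differ by a class pulled back from $Y$ exactly when they belong to the same factor. Fix a factor $a$ attached to a point centre $\Lambda$. There are then a factor $a'$, attached to some centre $\Lambda'$, and a bijection $j\mapsto j'$ from $J_\Lambda$ to $J_{\Lambda'}$, such that $\Delta_{a,j}$ is mapped to $\Delta_{a',j'}$. It follows that
\[\psi^*E_{i'}-\psi^*E_{j'}\sim E_i-E_j\qquad(i\ne j).\]
The prime divisors $\psi^*E_{i'}$ and $\psi^*E_{j'}$ are disjoint, and their push-forwards to $\PP^n$ have the same degree. Two hypersurfaces of $\PP^n$ meet in codimension $\le2$, whereas all centres have codimension $\ge3$. So both divisors are exceptional over $\PP^n$. Exceptional divisors are independent in $\Pic(Y_z)$, and therefore $\psi^*E_{j'}=E_j$.

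Now $\pi_*\Oh(\Delta_{a,j})=\sK_\Lambda(-E_j)$. Taking determinants gives $\psi^*L_{\Lambda'}\cong L_\Lambda$. Hence $\psi$ descends to an isomorphism $\Bl_\Lambda\PP^n\to\Bl_{\Lambda'}\PP^n$. The blow-up of $\PP^n$ at a point has only one birational contraction, so $\psi$ descends further to an automorphism of $\PP^n$. This automorphism sends $q_j$ to $q_{j'}$, and by (M3) it is the identity.

Thus $z$ and $z'$ have the same point centres. Those lying in $\PP(U\oplus0\oplus0)$ are the points of $Q_0$ and one further point, $p_0$. Hence $z=z'$ and $\psi$ is the identity. This holds on every fibre over $B/G$, which proves the last assertion.
\end{proof}

\begin{proposition}\label{prop.open}
The moduli map $\mu\colon\Sigma\to\Mb$ is an open immersion.
\end{proposition}

\begin{proof}
By Proposition \ref{prop.iso} and the last assertion of Lemma \ref{lem.compare}, the finite group $\Aut(X_z)$ acts trivially on the tangent space of $\Def_{X_z}$. So it acts trivially on the prorepresenting ring, which is $\widehat\Oh_{\Sigma,z}$ by Theorem \ref{thm.universal}. Therefore $\mu$ induces isomorphisms on completed local rings and is \'etale. It is injective by Proposition \ref{prop.iso}.
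\end{proof}

\begin{proposition}\label{prop.closed}
The set $\mu(Z)$ is closed in $\Mc$.
\end{proposition}

\begin{proof}
Let $X_0$ be a canonical model in the closure of $\mu(Z)$. There are a smooth pointed curve $(C,0)$, a family $\sX'\to C$ of canonical models with central fibre $X_0$, and a morphism $g\colon C\setminus\{0\}\to Z$, such that $\sX'\cong g^*\sX$ over $C\setminus\{0\}$. Extend $g$ to a morphism $C\to\overline Z$ and put $z=g(0)$. If $z\in Z$, then $X_0\cong X_z$ because $\Mb$ is separated. Assume then that $z\in Z'$.

Over the complement of the centres in $\PP^n\times\overline Z$, our construction uses only the vector bundles $V_\Lambda$ and the markers. It is therefore defined over all of $\overline Z$. This gives a flat family over $\overline Z$ whose fibre over each point $w$ is a dense open subset of $X_w$. Its pull-back to $C$ is birational to $\sX'$ over $C$. Its central fibre defines a prime divisor $E$ over $\sX'$, birational to $X_z$ and with centre in $X_0$.

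Suppose that $E\ne X_0$. The pair $(\sX',X_0)$ is plt by inversion of adjunction, so the discrepancies satisfy
\[ a(E,\sX')\ge a(E,\sX',X_0)+1>0 .\]
Take a resolution of $\sX'$ on which $E$ appears, and run a minimal model program over $\sX'$ \cite{BCHM}. By the negativity lemma, the program contracts $E$. Hence $E$ is uniruled, which is impossible since $X_z$ is of general type.

So $E=X_0$, and the canonical models $X_0$ and $X_z$ are birational, hence isomorphic. But by Proposition \ref{prop.open} the set $\mu(Z')$ is open and disjoint from $\mu(Z)$, so it does not meet the closure of $\mu(Z)$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem A and Corollary B]
Restrict the family $\sX$ to $Z$. Theorem \ref{thm.universal} gives (1) and (2), and Propositions \ref{prop.open} and \ref{prop.closed} give (3). If $Z$ is projective, the open set $\mu(Z)$ is proper, hence closed in $\Mb$.

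This also proves the ``if'' part of Corollary B. The converse holds because $\Mb$ is a disjoint union of projective schemes over $\mathbb{Q}$, and $\Mc$ is an open subscheme defined over $\mathbb{Q}$.
\end{proof}

\end{document}
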